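\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\bub}{\mathrm b}
\newcommand{\reg}{\mathrm r}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Blow-up rates without symmetry]{Universality and quantization of blow-up rates for wave maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study singularities of smooth wave maps $\phi:\R^{1+2}\to\Sp$, assuming neither symmetry nor closeness to a known solution. Suppose that the energy concentrating at $(T,0)$ is positive and less than twice that of the ground state. We prove that the upper limit $\ell$ of $(T-t)\|\partial_t\phi(t)\|_{L^\infty}$ near the backward light cone is a positive integer or $+\infty$. If $\ell$ is finite, then the rescaled solution converges to a single fixed harmonic map. Its scale is asymptotic to $2e^{-1}(T-t)e^{-\sqrt{|\log(T-t)|}}$ when $\ell=1$, and to $c(T-t)^\ell|\log(T-t)|^{-\ell/(\ell-1)}$ when $\ell\ge2$. The proof combines a regularity theorem in time, which is uniform in the concentration of the bubble, with a nonlocal equation for a complex scale parameter.
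\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Energy-critical wave maps}

A map $\phi$ from a region of $\R^{1+2}$ to $\Sp\subset\R^3$ is a \emph{wave map} if
\begin{equation}\label{eq:WM}
\Box\phi:=\partial_{tt}\phi-\Delta\phi=(|\nabla\phi|^2-|\partial_t\phi|^2)\phi .
\end{equation}
The energy $E=\int\mathbf e\,dx$, where $\mathbf e=\frac12|\nabla_{t,x}\phi|^2$, is conserved and scale invariant. Write $z=x_1+ix_2$, and identify $\C\cup\{\infty\}$ with $\Sp$ through
\[
Q(z)=\frac{(2x_1,\,2x_2,\,1-|z|^2)}{1+|z|^2}.
\]
The static solutions of finite energy, or harmonic maps, are then the rational functions of $z$ or of $\bar z$. Their energy is $4\pi|\deg|$, and $Q$ is the ground state.

The \emph{shape} of a singularity is understood in some generality. Sterbenz and Tataru \cite{ST} showed that every singularity produces a boosted harmonic map. Grinis \cite{Gr} proved an energy identity inside the light cone along a sequence of times. For energies slightly above $4\pi$, Duyckaerts, Jia, Kenig, and Merle \cite{DJKM} showed that the singular part approaches the family of travelling ground states. These results do not determine how fast the bubble shrinks, nor whether its orientation converges.

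Most of what is known about the \emph{rate} comes from constructions of corotational solutions. Write $\lambda(t)$ for the scale of the bubble. Krieger--Schlag--Tataru \cite{KST} and Gao--Krieger \cite{GK} obtained $\lambda=(T-t)^{1+\alpha}$ for all $\alpha>0$, with limited regularity across the light cone. Jendrej--Lawrie--Rodriguez \cite{JLR} related $\lambda$ to a prescribed radiation. Rapha\"el and Rodnianski \cite{RR} found a stable regime containing smooth solutions, and Kim \cite{Kim} proved that in this regime $\lambda$ is asymptotic to
\begin{equation}\label{eq:rate1}
\lambda_1(t)=2e^{-1}(T-t)e^{-\sqrt{|\log(T-t)|}} .
\end{equation}
For each integer $\ell\ge2$, Jeong \cite{Je} constructed smooth solutions with the rate
\begin{equation}\label{eq:ratel}
\lambda_\ell(t)=c\,\frac{(T-t)^\ell}{|\log(T-t)|^{\ell/(\ell-1)}},\qquad c>0 .
\end{equation}
Without symmetry, Krieger--Miao--Schlag \cite{KMS} proved a stability theorem for some of the rough solutions, and there are numerical experiments \cite{FP}. Colbrook \cite{Col} recently constructed smooth solutions with $\lambda=e^{-1/(T-t)}$ for many targets, including $\Sp$.

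We ask whether \eqref{eq:rate1} and \eqref{eq:ratel} are properties of the equation itself, or only of corotational symmetry and prepared initial data.

\subsection{Main results}

Put $s=T-t$. Let $\phi$ be a smooth ($C^\infty$) wave map on
\[
\cC_K=\{(t,x):t_0\le t<T,\ |x|\le Ks\}
\]
for some $K>1$. Define
\[
E_*=\lim_{t\to T}\int_{|x|\le s}\mathbf e\,dx,\qquad
\ell=\lim_{K\downarrow1}\ \limsup_{t\to T}\ (T-t)\|\partial_t\phi(t)\|_{L^\infty(|x|\le Ks)} .
\]
Both limits exist by monotonicity. We call $(T,0)$ a \emph{singular point} if $E_*>0$. By small energy regularity \cite{Tao}, every finite-time blow-up from smooth localized data has such a point.

\begin{thm}[Quantization without symmetry]\label{thm:main}
Assume $0<E_*<8\pi$. Then
\[
\ell\in\{1,2,3,\dots\}\cup\{+\infty\}.
\]
If $\ell<\infty$, then $E_*=4\pi$ and there is a constant matrix $R_*\in O(3)$ such that the difference $\varepsilon(t,x)=\phi(t,x)-R_*Q(x/\lambda_\ell(t))$ satisfies
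\begin{equation}\label{eq:conv}
\|\varepsilon(t)\|_{L^\infty}+\|\nabla\varepsilon(t)\|_{L^2}+\lambda_\ell(t)\|\nabla\varepsilon(t)\|_{L^\infty}+\|\partial_t\phi(t)\|_{L^2}\to0
\end{equation}
as $t\to T$, with all norms taken on $|x|\le s$. Here $\lambda_1$ is the universal function \eqref{eq:rate1}. For $\ell\ge2$, $\lambda_\ell$ is given by \eqref{eq:ratel} with some $c=c(\phi)>0$.
\end{thm}

\begin{cor}\label{cor:energy}
Let $\phi$ be a smooth wave map on $[0,T)\times\R^2$ whose data are constant outside a compact set. Assume that $E<8\pi$, or that $\phi$ has degree $\pm1$ and $E<12\pi$. Then the conclusions of Theorem~\ref{thm:main} hold at each singular point.
\end{cor}

\begin{rem}[Relation to earlier work]
By \cite[Corollary 4.3]{Kim}, the solutions of \cite{RR} have $\ell<\infty$. For smooth data we therefore recover the theorem of \cite{Kim}, by a different proof. In Theorem~\ref{thm:main}, even the factor $e^{-\sqrt{|\log(T-t)|}}$ is a conclusion. By \cite{RR,Kim,Je}, each rate in our list is attained by a smooth solution. To our knowledge, this is the first classification of blow-up rates for \eqref{eq:WM} without symmetry. Its form resembles the alternative between quantized and exotic rates proved in \cite{JKKK} for the integrable Calogero--Moser derivative NLS.
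\end{rem}

\begin{rem}[The case $\ell=\infty$]
Finiteness of $\ell$ is a scale invariant bound on the velocity alone. It roughly means that the bubble needs a time $\gtrsim T-t$ to change appreciably. The alternative $\ell=\infty$ cannot be removed: the degree one solutions of \cite{Col} belong to it, and their energy can be arbitrarily close to $4\pi$. We do not classify this case. In particular, we do not prove that it forces $\lambda$ to decay faster than every power in the rest frame of the bubble. Nor do we construct new solutions.
\end{rem}

\begin{rem}[Moving bubbles]
Lorentz transformations fixing $(T,0)$ preserve the class of conic neighborhoods of the backward light cone. Hence the finite case of the theorem applies after a boost whenever $|(\partial_t+v\cdot\nabla)\phi|\lesssim(T-t)^{-1}$ on $\cC_K$ for a constant $|v|<1$. The energy $E_*$ is then measured in the new frame.
\end{rem}

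\subsection{Strategy of the proof}

We work with the velocity $p=\partial_t\phi$ and the Bogomol'nyi field $w=\partial_1\phi+\phi\times\partial_2\phi$. They solve a Dirac system. This is a nonlinear, symmetry-free version of the conjugation used in \cite{RS,RR}; compare also \cite{KKO}.

\smallskip\noindent\emph{1. Concentration.} The bound on $p$ prevents concentrated energy from moving. Together with the compactness method of \cite{ST}, it shows that exactly one bubble forms and that $(p,w)\to0$ in $L^2$.

\smallskip\noindent\emph{2. Regularity in time.} We show that all time derivatives of $\phi$ obey scale invariant $L^r$ bounds, however small $\lambda/s$ may be. As in \cite{RR,Je}, the energy estimates require integration by parts in time. The repulsivity used there involves a sign for $\dot\lambda$, which we do not have. Instead, we reduce every critical term to a compact observable of the linearized flow and apply the RAGE theorem.

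\smallskip\noindent\emph{3. Decomposition.} The Carleman similarity principle gives an exact representation
\[
\phi=H(t,x)\cdot\frac{\zeta(t)}{z-a(t)},\qquad H\in SL_2(\C),
\]
in which $H$ does not concentrate. The complex number $\zeta$ records both scale and rotation. The regular part $H\cdot0$ is an approximate wave map, and we expand it at the tip of the cone.

\smallskip\noindent\emph{4. Modulation equation.} Viewed in the ambient space, $w$ solves a flat wave equation with a source concentrated in the bubble. Since $w$ is tangent to the sphere, one component nearly vanishes at $x=a(t)$. Duhamel's formula at this point gives, in essence,
\[
\int_{\sigma>\frac{\sqrt e}{2}|\zeta(t)|}\frac{\ddot\zeta(t-\sigma)}{\sigma}\,d\sigma-\frac{\dot\zeta^2}{2\zeta}\approx\text{a smooth function of }t .
\]
No corrected blow-up profile or eigenfunction expansion is needed. Related nonlocal laws appear in the constructions \cite{DPW} for the harmonic map flow and \cite{Pi} for global wave maps.

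\smallskip\noindent\emph{5. Integration.} We classify the solutions of this equation with slowly varying envelopes, in the spirit of \cite{Tao}. The quadratic term produces \eqref{eq:rate1}. The poles of the Mellin transform of the kernel produce \eqref{eq:ratel}.

\subsection{Organization of the paper}

Step 1 is carried out in Section~\ref{sec:conc}, Step 2 in Section~\ref{sec:reg}, and Steps 3--5 in Section~\ref{sec:blow}. The appendices contain three elliptic lemmas and an estimate for linear waves.

\subsection{Notation}

We write $\tau=-\log s$. A dot denotes $d/dt$, and a prime on a function of $\tau$ denotes $d/d\tau$. We use $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$, $B_\rho=B(0,\rho)$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. The notation $A\sim B$ means $A\lesssim B\lesssim A$. Constants may depend on $\phi$. The letter $\eta$ denotes an arbitrarily small positive number. To \emph{shrink the cone} means to increase $t_0$ and decrease $K>1$; we do this finitely many times.

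An estimate at time $t$ is in \emph{normalized units} if space-time has first been dilated about $(T,0)$ so that $s=1$ at that time. Norms are then taken on $B_K$. Given a scale $\lambda(t)$ and a center $a(t)$, we put $\nu=\lambda/s$ and, in normalized units, $d=\nu+|x-a|$. In these units we write
\begin{align*}
u=\cO_X(\mathfrak m)&\quad\text{if }\|\partial_t^ju\|_X\lesssim_j\mathfrak m\text{ for all }j\ge0,\\
u\prec\mathfrak m&\quad\text{if }|\partial_t^ju|\lesssim_{j,\eta}\nu^{-\eta}\mathfrak m\text{ pointwise, for all }j\ge0\text{ and }\eta>0 .
\end{align*}
We omit $X$ when $X=L^\infty$.

\section{Self-duality and concentration of energy}\label{sec:conc}

From now on we assume $0<E_*<8\pi$ and $\ell<\infty$. After shrinking the cone,
\begin{equation}\label{eq:V}
|\partial_t\phi|\lesssim s^{-1}\qquad\text{on }\cC_K .
\end{equation}
In this section we derive the first-order system and show that exactly one bubble forms.

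\subsection{The first-order system}

We regard $\phi^*T\Sp$ as a Hermitian line bundle in which multiplication by $i$ is $v\mapsto\phi\times v$. For tangent fields $u,v$, the product $u\bar v$ is a complex function. Let $D_\alpha$ be the covariant derivative and $D_\pm=D_1\pm iD_2$. Put
\[
p=\partial_t\phi,\qquad w=\partial_1\phi+i\partial_2\phi,\qquad q=\partial_1\phi-i\partial_2\phi,\qquad\Psi=(p,w).
\]
Then \eqref{eq:WM} and the identity $D_\alpha\partial_\beta\phi=D_\beta\partial_\alpha\phi$ give
\begin{equation}\label{eq:dirac}
D_tp=D_-w,\qquad D_tw=D_+p,\qquad D_tq=D_-p .
\end{equation}
The curvature of the sphere gives
\[
[D_t,D_+]=\Omega:=\tfrac12(p\bar q-w\bar p),\qquad[D_t,D_-]=-\bar\Omega,\qquad|[D_+,D_-]|\lesssim|\nabla\phi|^2 .
\]
Since $\frac12\partial_t|\Psi|^2=\Re\,2\partial(w\bar p)$, the norm $\|\Psi(t)\|_{L^2(B_{Ks})}$ is nonincreasing.

To a tangent field $v$ we associate $\hat v=v-i\,\phi\times v\in\C^3$, where now $i$ is the scalar in $\C^3$. The map $v\mapsto\hat v$ is complex linear, and
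\begin{equation}\label{eq:hat}
\partial_\alpha\hat v=\widehat{D_\alpha v}-(v\,\overline{\partial_\alpha\phi})\phi,\qquad\text{so that}\qquad2\partial\hat v=\widehat{D_-v}-(v\bar w)\phi .
\end{equation}
Thus \eqref{eq:dirac} has the flat form
\begin{equation}\label{eq:flat}
\begin{aligned}
\partial_t\hat p&=2\partial\hat w+\mathcal F,&\mathcal F&=(|w|^2-|p|^2)\phi,\\
\partial_t\hat w&=2\bar\partial\hat p+\mathcal G,&\mathcal G&=(p\bar q-w\bar p)\phi .
\end{aligned}
\end{equation}
The second line holds for every smooth map into $\Sp$. So does
\begin{equation}\label{eq:cons}
\phi\times\Box\phi=\partial_t(\phi\times p)-\partial_1(\phi\times w)-\partial_2w .
\end{equation}

\subsection{Formation of one bubble}

\begin{prop}[One bubble]\label{prop:bubble}
We have $E_*=4\pi$. After reflecting the target if necessary, there are $\lambda(t)>0$, $a(t)\in\C$, and $R(t)\in SO(3)$ such that $\lambda+|a|=o(s)$ and
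\begin{equation}\label{eq:bubble}
\|\Psi(t)\|_{L^2(B_{Ks})}+\Big\|\nabla\Big(\phi(t)-RQ\Big(\frac{\cdot-a}{\lambda}\Big)\Big)\Big\|_{L^2(B_{Ks})}\to0 .
\end{equation}
There is $c>0$ such that $\lambda(t')\sim\lambda(t)$ and $|a(t')-a(t)|\lesssim\lambda(t)$ for $|t'-t|\le cs$. If $t_n\to T$, then
\[
R(t_n)^{-1}\phi\big(t_n+\lambda(t_n)t,\ a(t_n)+\lambda(t_n)x\big)\to Q(x)
\]
in $H^1_{\rm loc}(\R^2)$, locally uniformly in $t$.
\end{prop}

\begin{proof}
Steps 2 and 3 follow \cite{ST}. Step 4 is a version of the arguments in \cite{BC,Gr}, simplified by \eqref{eq:V}.

\textbf{Step 1.} No concentration away from the axis.

For $1\le k\le K$, the function $E_k(t)=\int_{B_{ks}}\mathbf e$ satisfies $-\dot E_k\ge(k-1)\int_{|x|=ks}\mathbf e$. Integration in $k$ and $t$ gives $\int(E_K-E_{K'})\frac{dt}s<\infty$ for $1<K'<K$. Both energies have limits, so
\begin{equation}\label{eq:outside}
E_K-E_{K'}\to0 .
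\end{equation}
Let $\psi=\psi(x)$ be Lipschitz. As long as its support lies in $B_{Ks}$, \eqref{eq:V} gives
\[
\Big|\frac d{dt}\Big(\int\psi^2\mathbf e\Big)^{1/2}\Big|\lesssim s^{-1}\|\nabla\psi\|_{L^2}.
\]
We integrate this until the support of $\psi$ lies in a region covered by \eqref{eq:outside}. For a cutoff to a shell of width $\delta s$ around $|x|=s$, this takes a time $O(\delta s)$, and $\|\nabla\psi\|_{L^2}\sim\delta^{-1/2}$. For a logarithmic cutoff around a point $x_0$ with $|x_0|\ge\delta s$, it takes a $\tau$-interval of length $O(|\log\delta|)$, and $\|\nabla\psi\|_{L^2}$ can be made arbitrarily small. Hence, for small $\delta>0$,
\begin{gather}
\limsup_{t\to T}\int_{||x|-s|\le\delta s}\mathbf e\lesssim\delta,\label{eq:shell}\\
\lim_{\mu\to0}\limsup_{t\to T}\sup_{|x_0|\ge\delta s}\int_{B(x_0,\mu s)\cap B_{Ks}}\mathbf e=0.\label{eq:noconc}
\end{gather}
In particular $E_K\to E_*$.

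\textbf{Step 2.} Asymptotic self-similarity.

Let $S=s\partial_t-x\cdot\nabla$, $S_\epsilon=S+\epsilon\partial_t$, and $\sigma_\epsilon=((s+\epsilon)^2-|x|^2)^{1/2}$. Contracting the stress-energy tensor with $S_\epsilon/\sigma_\epsilon$ gives a current whose divergence is, up to sign, $|S_\epsilon\phi|^2/\sigma_\epsilon^3$. Integrate it over $\{s_1\le s\le2^Ns_1,\ |x|\le s\}$, with $\epsilon=\delta s_1$, and let $s_1\to0$.

The lateral term is at most $C_{\delta,N}$ times the energy flux, so it tends to zero. Summing \eqref{eq:shell} over dyadic shells shows that the horizontal terms are eventually bounded independently of $\delta$ and $N$. Thus $\iint s^{-3}|S\phi|^2\lesssim N^{-1}+\delta^2$ on one of the $N$ dyadic slabs. We obtain a sequence of dilates $\phi_n$ about $(T,0)$ with
\[
S\phi_n\to0\quad\text{in }L^2(1\le s\le2,\ |x|\le s).
\]

\textbf{Step 3.} Vanishing of the kinetic energy.

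We use \cite[Proposition 5.1]{ST}: if wave maps on a cube have small energy, and their derivatives along a smooth timelike field tend to zero in $L^2$, then a subsequence converges strongly in $H^1$ on a smaller cube. By \eqref{eq:noconc}, we may assume that $\phi_n$ converges in $H^1_{\rm loc}(0<|x|<s)$.

The limit is a function of $x/s$. It is a harmonic map on the hyperbolic disc, with a removable singularity at the center. By \eqref{eq:outside}, its boundary trace is constant. In polar coordinates $(\rho,\theta)$, its conformal energy density is
\[
\sqrt{1-\rho^2}\,|\partial_\rho\phi|^2+\frac{|\partial_\theta\phi|^2}{\rho^2\sqrt{1-\rho^2}} .
\]
The first term is integrable. By the Pohozaev identity, the two terms have the same integral on each circle. A harmonic map of a disc with finite energy and constant boundary value is constant \cite{Le,Qi}.

Together with \eqref{eq:outside} and \eqref{eq:shell}, this shows that $\nabla_{t,x}\phi_n\to0$ in $L^2(1\le s\le2,\ \delta\le|x|\le Ks)$ for each $\delta>0$. By \eqref{eq:V}, $\partial_t\phi_n\to0$ in $L^2$ on the whole slab.

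\textbf{Step 4.} The energy identity.

Let $j_0=\phi_n\times\partial_t\phi_n$ and $j=\phi_n\times\nabla\phi_n$. Then
\[
\operatorname{div}j=\partial_tj_0,\qquad\partial_tj=\nabla j_0+2\partial_t\phi_n\times\nabla\phi_n .
\]
Solve $\Delta\alpha=\operatorname{div}j$ with $\alpha(t)\in H^1_0(B_1)$. Then $\partial_t\alpha$ is the sum of $j_0$, the harmonic function with boundary values $-j_0$, and a term bounded in $H^1_0$. By \eqref{eq:V}, it is bounded in $L^2$. For a time cutoff $\chi$ we get
\[
\iint\chi|\nabla\alpha|^2=\iint\partial_t(\chi\alpha)\cdot j_0\to0 .
\]

We can therefore select time slices on which $\operatorname{div}j\to0$ in $H^{-1}(B_1)$, the kinetic energy tends to zero, and the energy outside $B_{1/4}$ tends to zero. Modify the slices outside a suitable circle in $B_{1/2}\setminus B_{1/4}$, at energy cost $o(1)$, so that they are constant outside $B_{1/2}$. We get maps $u_n:\R^2\to\Sp$ with
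\[
\tfrac12\|\nabla u_n\|_{L^2}^2\to E_*,\qquad\operatorname{div}(u_n\times\nabla u_n)\to0\ \text{ in }\dot H^{-1}.
\]

Every weak limit of translates and dilates of $u_n$ is harmonic. Since $E_*<8\pi$, after passing to a subsequence there is at most one nonconstant limit, up to equivalence of the parameters, and it has degree $\pm1$. Let $Q_n$ be this limit scaled back, or a constant if there is none. Then $u_n-Q_n\to0$ in BMO, since discs with nonvanishing mean oscillation would produce another nonconstant limit.

By \cite{CLMS}, the Jacobian of two functions $f,g$ has $\dot H^{-1}$ norm $\lesssim\|f\|_{\rm BMO}\|\nabla g\|_{L^2}$. As $\operatorname{curl}(u\times\nabla u)=2\partial_1u\times\partial_2u$, both the divergence and the curl of $u_n\times\nabla u_n-Q_n\times\nabla Q_n$ tend to zero in $\dot H^{-1}$. Hence $\|\nabla u_n\|_{L^2}-\|\nabla Q_n\|_{L^2}\to0$. It follows that $E_*=4\pi$ and $\nabla(u_n-Q_n)\to0$ in $L^2$.

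After a reflection, $Q_n$ has degree one. Then $\|\Psi\|_{L^2(B_{Ks})}\to0$ along a sequence of times, and hence as $t\to T$ by monotonicity.

\textbf{Step 5.} All times.

By \eqref{eq:outside}, $\phi(t)$ can be modified near $|x|=Ks$ and extended to $\R^2$ at energy cost $o(1)$. The extension has degree one and energy $4\pi+o(1)$. For maps of degree one, the squared $\dot H^1$ distance to the family $RQ((\cdot-a)/\lambda)$ is bounded by a constant times the energy minus $4\pi$ \cite[Theorem 2.4]{BMS}. This proves \eqref{eq:bubble}. Now \eqref{eq:outside} gives $\lambda=o(s)$, and \eqref{eq:noconc} gives $a=o(s)$.

Let $t_n\to T$ and $|t_n'-t_n|\le c(T-t_n)$, and rescale $\phi(t_n')$ by the parameters at $t_n$. By \eqref{eq:V}, each weak limit is within $O(c)$ of $Q$ in $L^\infty$. For small $c$ it is nonconstant. By \eqref{eq:bubble}, the parameters at $t_n'$ and $t_n$ are then comparable and the convergence is strong. If $t_n'-t_n=o(T-t_n)$, the limit is $Q$. This proves the last two assertions.
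\end{proof}

\section{Regularity in time}\label{sec:reg}

This section shows that the bound on one time derivative propagates to all of them.

\begin{prop}[Regularity in time]\label{prop:reg}
After shrinking the cone, we have in normalized units, for all $j\ge0$ and $r<\infty$,
\[
\|\partial_t^j\phi\|_{L^r}+\|d\,\nabla\partial_t^j\phi\|_{L^r}+\|\nabla\partial_t^jw\|_{L^r}+\|d^{-1}\partial_t^jw\|_{L^r}\lesssim_{j,r}1 .
\]
\end{prop}

\subsection{Commuted equations and cells}

A subscript $m$ on $p,w,q,\Psi$ denotes $D_t^m$. From \eqref{eq:dirac},
\begin{equation}\label{eq:comm}
p_{m+1}=D_-w_m+f_m,\qquad w_{m+1}=D_+p_m+g_m,\qquad q_{m+1}=D_-p_m+\tilde g_m,
\end{equation}
where
\[
f_m=-\sum_{k<m}\binom mk(\partial_t^{m-1-k}\bar\Omega)\,w_k,\qquad g_m=\sum_{k<m}\binom mk(\partial_t^{m-1-k}\Omega)\,p_k ,
\]
and $\tilde g_m$ is $g_m$ with $-\bar\Omega$ in place of $\Omega$. For $m\ge1$ it follows that
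\begin{gather}
\tfrac12\partial_t|\Psi_m|^2=\Re\,2\partial(w_m\bar p_m)+\Re(f_m\bar p_m+g_m\bar w_m),\label{eq:energy}\\
(D_t^2-D_+D_-)w_{m-1}=g_m+D_+f_{m-1}.\label{eq:second}
\end{gather}

A \emph{cell} is a cylinder $\{|t-t_1|<2\mu,\ |x-x_1|<2\mu\}\subset\cC_K$ with $\mu\le c(T-t_1)$, where $c$ is a small constant. A statement holds on \emph{late} cells if it holds when $t_1$ is close enough to $T$, depending on the parameters in the statement.

We rescale each cell to $U=(-2,2)\times B_2$, so that $|p|\le1$. On a cell, $\lambda$ and $a$ denote the rescaled parameters at the time $t_1$. We set $d=\min(1,\lambda+|x-a|)$ and $\Gamma_A=B(a,A\lambda)$. Here $\lambda$ need not be small, and $a$ need not lie in $B_2$. By Proposition~\ref{prop:bubble}, for each $\eta$ there are $A$ and $\delta$ such that, at all times in a late cell,
\begin{equation}\label{eq:small}
\|\Psi\|_{L^2(B_2)}+\|\nabla\phi\|_{L^2(B_2\setminus\Gamma_A)}+\sup_x\|\nabla\phi\|_{L^2(B_2\cap B(x,\delta\lambda))}\le\eta .
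\end{equation}

Tangent fields $v$ with compact support in $B_2$ satisfy
\begin{equation}\label{eq:hardy}
\|d^{-1}v\|_{L^r}\lesssim\|\nabla v\|_{L^r}\quad(r>2),\qquad\|d^{-1}v\|_{L^r}\lesssim\|\nabla v\|_{L^2}\quad(r<2).
\end{equation}
The second bound follows from the H\"older and Sobolev inequalities. For the first, let $v^\circ$ be the mean of $v$ over $\Gamma_1$. Hardy's inequality controls $(v-v^\circ)/(\lambda+|x-a|)$. Since $v\cdot\phi=0$, and $\phi$ is close to a bubble on $\Gamma_1$, we also have
\begin{equation}\label{eq:mean}
|v^\circ|\lesssim\lambda^{-2}\int_{\Gamma_1}|v^\circ\cdot\phi|\le\lambda^{-2}\int_{\Gamma_1}|v-v^\circ|\lesssim\lambda^{1-2/r}\|\nabla v\|_{L^r(\Gamma_1)},
\end{equation}
which controls $v^\circ/(\lambda+|x-a|)$.

\subsection{Local energy decay}

\begin{lem}\label{lem:decay}
Let $U'\Subset U''\Subset U$ be cylinders and let $A,\eta>0$. There is $C$ such that, on late cells, every smooth tangent field with $(D_t^2-D_+D_-)v=g+D_+f$ satisfies
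\begin{multline*}
\||\nabla\phi|v\|_{L^2(U')}+\|\mathbf 1_{\Gamma_A}d^{-1}v\|_{L^2(U')}\\
\le\eta\|(D_tv,\nabla v)\|_{L^2(U'')}+C\|(v,\ |w|v,\ f,\ \min(1,\lambda)g)\|_{L^2(U'')} .
\end{multline*}
\end{lem}

\begin{proof}
\textbf{Step 1.} Reduction to the core.

Take a partition of unity subordinate to the exterior region and to finitely many of the small discs in \eqref{eq:small}. Apply Lemma~\ref{lem:trace} to each piece of a cutoff of $|v|$. This bounds the first term on the left by the right side plus a multiple of the second term, with a larger $A$. Since $A$ and $\eta$ are arbitrary, it suffices to treat the second term. This is trivial if $\lambda$ is bounded below.

For small $\lambda$, we sum the following estimate over consecutive time intervals. Given $A$ and $\eta$, there are $\Theta$, $A'$, and $C$ such that
\begin{equation}\label{eq:core}
\lambda^{-1}\|v\|_{L^2(J\times\Gamma_A)}\le\eta\|(D_tv,\nabla v)\|_{L^2(J\times\Gamma_{A'})}+C\|(f,\lambda g)\|_{L^2(J\times\Gamma_{A'})}
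\end{equation}
for all late intervals $J$ of length $\Theta\lambda$. In proving \eqref{eq:core}, we may take the parameters at the left endpoint of $J$, by Proposition~\ref{prop:bubble}.

\textbf{Step 2.} The static problem.

Let $\phi=Q$. By Lemma~\ref{lem:flat}, $\|D_-v\|_{L^2}\sim\|\nabla v\|_{L^2}\gtrsim\||\nabla Q|v\|_{L^2}$. The equation $\partial_t^2v=D_+D_-v$ thus defines a unitary group for the norm $(\|D_-v\|_{L^2}^2+\|\partial_tv\|_{L^2}^2)^{1/2}$. The map $(v,\partial_tv)\mapsto v|_{B_A}\in L^2$ is compact.

In the frame $\partial_1Q/|\partial_1Q|$, the operator $-D_+D_-$ acts on the $n$-th angular mode as
\[
-\partial_\rho^2-\frac1\rho\partial_\rho+\frac{n^2}{\rho^2(1+\rho^2)}+\frac{(n-2)^2}{1+\rho^2}.
\]
The potential is $O(\rho^{-2})$ at infinity, so there is no positive eigenvalue. A static solution in the energy space has $D_-v=0$, and so vanishes. Hence the group has no eigenvectors. For such a group, the time averages of the conjugates of a compact operator tend to zero in norm (the RAGE theorem, \cite[Theorem 5.8]{CFKS}). Therefore
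\begin{equation}\label{eq:rage}
\int_{-\Theta}^\Theta\|v(t)\|_{L^2(B_A)}^2dt\le o(\Theta)\,\|\nabla_{t,x}v(0)\|_{L^2}^2\qquad(\Theta\to\infty),
\end{equation}
uniformly in $v$.

\textbf{Step 3.} Compactness.

Fix a large $\Theta$ and put $A'=A+\Theta+1$. Suppose that \eqref{eq:core} fails with $C=n$ on intervals tending to $T$. Rescale to $\lambda=1$, $a=0$, $R=I$, and normalize the left side to $1$. The fields $v_n$ are bounded in $H^1((0,\Theta)\times B_{A'})$, and $f_n,g_n\to0$ in $L^2$.

The maps converge to $Q$ strongly in $H^1$. We can therefore pass to the limit in the weak form of the equation, using tangential projections of smooth test fields. The limit $v$ solves the static problem on the cylinder, with
\[
\|v\|_{L^2((0,\Theta)\times B_A)}=1,\qquad\|\nabla_{t,x}v\|_{L^2((0,\Theta)\times B_{A'})}\le\eta^{-1}.
\]

At some time, $\|\nabla_{t,x}v\|_{L^2(B_{A'})}^2\le\eta^{-2}\Theta^{-1}$. Extend the velocity by zero. Extend the position by inversion in $\partial B_{A'}$, followed by tangential projection. By \eqref{eq:mean} and Poincar\'e's inequality on the sphere, the energy increases at most by a factor independent of $A'$. Finite speed of propagation and \eqref{eq:rage} now give $1\le\eta^{-2}o(\Theta)/\Theta$. This is false for large $\Theta$.
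\end{proof}

\subsection{Estimate of the commutators}

On a cell, put $Y=1+\|\Psi_m\|_{L^2(U)}$.

\begin{lem}\label{lem:comm}
Let $m\ge1$. If $m\ge2$, assume that $\sup_t\|\Psi_1(t)\|_{L^2(B_2)}\lesssim1$. Let $\chi$ be supported in $[-1,1]\times B_1$, with $|\chi|+|\partial_t\chi|\le1$. For every $\eta$, on late cells,
\[
\Big|\iint\chi\Re(f_m\bar p_m+g_m\bar w_m)\Big|\le\eta Y^2+C_{m,\eta}.
\]
Moreover, if $m=1$, then $\sup_{|t|\le1}\|\Psi_1(t)\|_{L^2(B_1)}\lesssim Y$.
\end{lem}

\begin{proof}
All estimates below are interior estimates in $U$. We integrate the term $g_m\bar w_m$ by parts in time. It is then bounded by the integral of
\begin{equation}\label{eq:normal}
|w_{m-1}|\,(|D_tg_m|+|g_m|).
\end{equation}

\textbf{Step 1.} The case $m=1$.

Let $N(t)=1+\|\Psi_1(t)\|_{L^2(B_2)}$, and let $\psi$ be a spatial cutoff. The embedding $W^{1,1}\subset L^2$ gives
\[
\|\psi|w|^2\|_{L^2}\lesssim\|w\|_{L^2(B_2)}\big(\|\nabla(\psi w)\|_{L^2}+1\big).
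\]
Since $\|w\|_{L^2}=o(1)$ and $D_-w=p_1$, Lemma~\ref{lem:flat} yields
\begin{equation}\label{eq:wH1}
\|\nabla(\psi w)\|_{L^2}+\|\psi|\nabla\phi|w\|_{L^2}\lesssim N,\qquad\|\psi|w|^2\|_{L^2}=o(1)N .
\end{equation}
Integration by parts and $|p|\le1$ give $\|D_-(\psi p)\|_{L^2}^2\le\|D_+(\psi p)\|_{L^2}^2+O(1)$. Hence $\|\psi q_1\|_{L^2}\lesssim N$. Also,
\[
|f_1|\lesssim|\nabla\phi||w|,\qquad|g_1|\lesssim|\nabla\phi|,\qquad|D_tg_1|\lesssim|\nabla\phi||p_1|+|q_1|+|w_1| .
\]
At each time, the error is therefore $\lesssim N\|\psi|\nabla\phi|w\|_{L^2}+N$. Lemma~\ref{lem:decay}, with $v=w$, $f=0$, and $g=g_1$, proves the first assertion.

By \eqref{eq:energy} and the same bounds, the time derivative of $\int\psi^2(\frac12|\Psi_1|^2-\Re\,g_1\bar w)$ is $O(N^2)$. The correction term is $O(1)$. This proves the second assertion.

\textbf{Step 2.} Orders.

Now let $m\ge2$. For real $0\le j\le2m$, the symbol $[j]$ denotes a function with
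\[
\|[j]\|_{L^{2m/j}(U')}\lesssim_{U'}Y^{j/m}\qquad\text{for every }U'\Subset U .
\]
The symbol $[j^+]$ denotes a function that is $[j+\delta]$ for all small $\delta>0$. Orders add under multiplication, and $[i]$ is also $[j]$ when $i\le j$. If $j<2m$, then the integral of $[j]$ is at most $\eta Y^2+C_\eta$.

We have $p=[0]$ and $p_m,w_m=[m]$. By \eqref{eq:wH1}, $w=[0^+]$. Apply the Gagliardo--Nirenberg inequality in $t$, in a parallel frame, and then H\"older's inequality in $x$. This gives
\begin{equation}\label{eq:orders}
p_j=[j],\qquad w_j=[j^+]\qquad(0\le j\le m).
\end{equation}

At each time, cover the interior of $B_2$ by boundedly overlapping discs on which \eqref{eq:small} makes the energy small. Their radii can be taken $\sim d$ outside $\Gamma_{2A}$, and $\sim_\eta d$ inside. By \eqref{eq:wH1}, $w$ is small in $L^4$. Lemma~\ref{lem:sim} then shows, after enlarging $A$, that
\begin{equation}\label{eq:grad}
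|\nabla\phi|\le C\eta\,d^{-1}+C_\eta\mathbf 1_{\Gamma_A}d^{-1}+[0^+],
\end{equation}
and that $\phi$ has small oscillation on each disc. In Steps 3 and 4 we use this for one fixed $\eta$.

\textbf{Step 3.} Derivatives of $q$.

We claim that
\begin{equation}\label{eq:q}
|q_j|+|D_\pm p_{j-1}|\le d^{-1}[(j-1)^+]+[j^+]\qquad(1\le j\le m).
\end{equation}
If this holds up to the index $j$, then \eqref{eq:orders} gives
\begin{equation}\label{eq:Omega}
\big|\partial_t^j\Omega-\tfrac12p_j\bar q\big|\le d^{-1}[(j-1)^+]+[j^+],\qquad|\partial_t^j\Omega|\le d^{-1}[j]+[j^+].
\end{equation}
For $j=0$, these bounds hold with the term $d^{-1}[(j-1)^+]$ omitted.

Assume \eqref{eq:q} below the index $j$. Then $|g_{j-1}|+|\tilde g_{j-1}|\le d^{-1}[j-1]+[j]$. On each disc of the cover, choose a unit tangent frame that is a smooth function of $\phi$. Its connection form is $O(|\nabla\phi|)$. Let $u$ be the component of $p_{j-1}$ in this frame, and let $\psi$ be a cutoff to the disc. By \eqref{eq:comm}, on the disc,
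\[
|\bar\partial(\psi u)|\lesssim|w_j|+|g_{j-1}|+(|\nabla\phi|+d^{-1})|p_{j-1}|\le d^{-1}[j-1]+[j^+].
\]
The Beurling transform, which maps $\bar\partial(\psi u)$ to $\partial(\psi u)$, is bounded on $L^r$ for $1<r<\infty$. Apply it to the two parts separately, and sum over the discs. This gives \eqref{eq:q} for $D_\pm p_{j-1}$, and then for $q_j$ by \eqref{eq:comm}.

\textbf{Step 4.} Derivatives of $w$.

We claim that
\begin{equation}\label{eq:w}
\begin{gathered}
f_k=[k],\qquad\nabla w_k=[k+1]\qquad(0\le k\le m-1),\\
d^{-1}w_k=[k+1]\quad(0\le k\le m-2),\qquad d^{-1}w_{m-1}=[m^+].
\end{gathered}
\end{equation}
Assume this below the index $k$. Then \eqref{eq:orders} and \eqref{eq:Omega} give $f_k=[k]$. Hence $D_-w_k=p_{k+1}-f_k=[k+1]$. Also $|w||w_k|=[k^+]$. Lemma~\ref{lem:flat} and \eqref{eq:hardy} complete the induction.

\textbf{Step 5.} A small factor.

We claim that, for every $\eta$ and on late cells,
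\begin{equation}\label{eq:gain}
\||\nabla\phi|w_k\|_{L^{2m/(k+1)}(U')}\le\eta Y^{(k+1)/m}+C_\eta\qquad(1\le k\le m-1).
\end{equation}
Apply Lemma~\ref{lem:decay} to \eqref{eq:second}. Each of $w_{m-1}$, $|w|w_{m-1}$, $f_{m-1}$, and $\min(1,\lambda)g_m$ is $[(m-1)^+]$. This proves \eqref{eq:gain} for $k=m-1$. It also proves the same bound for $\mathbf 1_{\Gamma_A}d^{-1}w_{m-1}$, for any $A$.

Now let $1\le k\le m-2$. The weight $\mathbf 1_{\Gamma_A}d^{-1}$ is independent of $t$. We can therefore interpolate in $t$ between the last bound and $d^{-1}w=[1]$. This gives \eqref{eq:gain} with $\mathbf 1_{\Gamma_A}d^{-1}$ in place of $|\nabla\phi|$. The claim follows from \eqref{eq:grad}, \eqref{eq:orders}, and \eqref{eq:w}.

\textbf{Step 6.} Conclusion.

By \eqref{eq:Omega} and \eqref{eq:w}, the expression \eqref{eq:normal} is at most $|\nabla\phi||w_{m-1}|[m]+[(2m-1)^+]$. Similarly,
\[
|f_m+\tfrac12\bar p_{m-1}qw|\le\sum_{k=1}^{m-1}|\nabla\phi||w_k|[m-1-k]+[(m-1)^+].
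\]
By \eqref{eq:gain}, all these terms are acceptable. It remains to treat $\bar p_m\bar p_{m-1}qw=\frac12D_t(\bar p_{m-1}^2)\,qw$. One more integration by parts bounds it by the integral of
\[
|p_{m-1}|^2\big(|q||w_1|+|q_1||w|+|q||w|\big)\le[2m-2]\big(|\nabla\phi||w_1|+[1^+]\big).
\]
This is acceptable by \eqref{eq:gain} with $k=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reg}}

Fix $1<K'<K$ and a small $s_1>0$. On $\cC_K\cap\{s>s_1\}$, put
\[
h=s\Big[\Big(1-\frac{s_1}s\Big)\min\Big(K-K',\,K-\frac{|x|}s\Big)\Big]^{2m+3},\qquad\mu=\min(s-s_1,\,Ks-|x|).
\]
Since $K'>1$, differentiation gives $\partial_th+|\nabla h|\le-ch/\mu$. Also $|\partial_th|\lesssim h/\mu$ and $h\lesssim s(\mu/s)^{2m+3}$.

Multiply \eqref{eq:energy} by $h$ and integrate. Decompose the error term by a partition of unity subordinate to boundedly overlapping cells of size $\sim\mu$. The part away from the time $T$ is bounded, because $\phi$ is smooth. On the late cells we apply Lemma~\ref{lem:comm}. Undoing the scaling, we get
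\[
c\iint\frac h\mu|\Psi_m|^2\le C_\eta+C\eta\iint\frac h\mu|\Psi_m|^2+C_\eta\iint h\,\mu^{-2m-3}.
\]
The last integral is $O(s_1^{1-2m})$. For small $\eta$ we conclude that
\[
\iint_{2s_1\le s\le4s_1,\ |x|\le K's}|\Psi_m|^2\lesssim s_1^{1-2m},
\]
uniformly in $s_1$. Thus $Y\lesssim1$ on cells of size $\sim s$ in $\cC_{K'}$.

We use this first with $m=1$. After shrinking the cone, the last assertion of Lemma~\ref{lem:comm} gives $\|\Psi_1(t)\|_{L^2(B_{Ks})}\lesssim s^{-1}$. The hypothesis of that lemma for $m\ge2$ now holds on every cell. Shrinking the cone once more, we get $Y\lesssim_m1$ for all $m$.

Since $m$ is arbitrary, \eqref{eq:orders}--\eqref{eq:w} show that $p_j$, $d\nabla\phi$, $d\nabla p_j$, $\nabla w_j$, and $d^{-1}w_j$ are bounded in every $L^r_{t,x}$ with $r<\infty$. Now $\partial_t^j\phi$ is a polynomial in $\phi$ and the $p_i$, and $\partial_t^jw$ is a sum of such polynomials times the $w_k$. This gives the desired bounds in $L^r_{t,x}$. Sobolev's inequality in $t$ makes them uniform in time. \qed

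\section{Blow-up analysis}\label{sec:blow}

We now turn Proposition~\ref{prop:reg} into a closed equation for the bubble, and integrate it.

The group $SL_2(\C)$ acts on $\Sp$ by M\"obius transformations, and $SU(2)$ acts by rotations. We denote both this action and its derivative by a dot. Let $\xi\in\mathfrak{sl}_2(\C)$ be the element of least norm with
\begin{equation}\label{eq:xi}
2\,\xi\cdot\phi=w .
\end{equation}
It is smooth in $\phi$ and linear in $w$. By Proposition~\ref{prop:reg}, $\xi=\cO_{W^{1,r}}(1)$ for all $r<\infty$.

\subsection{Decomposition of solutions}

Let $\epsilon(t)\to0$ be positive and comparable to a constant on each dyadic interval of $s$. Suppose that, in normalized units,
\begin{equation}\label{eq:eps}
\|w\|_{L^r}+\|\nabla_{t,x}\phi\|_{L^2(B_K\setminus B_{1/4})}\lesssim_r\epsilon\qquad\text{for all }r<\infty .
\end{equation}
Such a function exists by Propositions~\ref{prop:bubble} and~\ref{prop:reg}, which give $\|w\|_{L^\infty}\to0$ by interpolation.

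\begin{lem}[Decomposition]\label{lem:dec}
After shrinking the cone, there are smooth functions $\zeta(t)\ne0$, $a(t)$, $R(t)\in SU(2)$, and $H(t,x)\in SL_2(\C)$ such that
\[
\phi=H\cdot\frac\zeta{z-a},\qquad\bar\partial H=\xi H,\qquad H-R=\cO_{C^1}(\epsilon^{8/9}),\qquad\dot R=\cO(\epsilon^{8/9}).
\]
In Propositions~\ref{prop:bubble} and~\ref{prop:reg} we may use this center $a$ and the scale $\lambda=|\zeta|$. Moreover, with $y=(z-a)/\zeta$,
\begin{equation}\label{eq:par}
|\dot\zeta|+|\dot a|\lesssim\nu,\qquad\zeta\prec\nu,\qquad\dot a\prec\nu,\qquad y\prec\langle y\rangle .
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:sim} to $\chi(x/s)\xi$, where the cutoff $\chi$ equals one on a disc of radius greater than one. We get a matrix $G$ such that $F=G^{-1}\cdot\phi$ is holomorphic on this disc. Differentiating the integral equation for $G$ in time gives $G=\cO_{W^{2,r}}(1)$. Also $\|G-I\|_{W^{1,r}}\lesssim\epsilon$. Interpolation in $t$ and $x$ gives $G-I=\cO_{C^1}(\epsilon^{1-\eta})$.

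Consider an annulus containing the circles $|z|=1$ and $|z|=K'$, for some $K'>1$. There $\|\nabla_{t,x}F\|_{L^2}\lesssim\epsilon^{1-\eta}$, so $F$ has small oscillation on a slightly smaller annulus. In a chart, all $\partial_t^jF$ are holomorphic and bounded in $L^2$. Interior estimates and interpolation give $\nabla_{t,x}F=\cO(\epsilon^{1-\eta})$ on the smaller annulus.

Let $R(t)$ be a horizontal lift to $SU(2)$ of the curve $t\mapsto F(t,z)|_{z=s}$, so that this curve is $R(t)\cdot0$. Then $\dot R=\cO(\epsilon^{1-\eta})$, and the meromorphic function $R^{-1}\cdot F$ is $\cO(\epsilon^{1-\eta})$ on the annulus. It takes all values outside a small disc equally often, and its spherical area is $4\pi+o(1)$. So it has exactly one pole, which is simple:
\[
R^{-1}\cdot F=\frac\zeta{z-a}+F_0 .
\]
Here $F_0$ is the Cauchy integral of $R^{-1}\cdot F$ over $|z|=K'$. Hence $F_0=\cO_{C^1}(\epsilon^{1-\eta})$ on smaller discs. We set $H=GR\left(\begin{smallmatrix}1&F_0\\0&1\end{smallmatrix}\right)$. Since $H-R\to0$ in $C^1$, \eqref{eq:bubble} holds with the new scale and center.

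On the disc $|y|\le1$, the function $y=1/(H^{-1}\cdot\phi)$ is a smooth function of $(H,\phi)$. By Proposition~\ref{prop:reg}, each $\partial_t^jy$ is bounded in $L^r$ of this disc. It is affine in $y$, so $|\partial_t^jy|\lesssim\nu^{-2/r}\langle y\rangle$ everywhere. By \eqref{eq:V}, the first derivative $\partial_ty=-(\dot a+\dot\zeta y)/\zeta$ is bounded on $|y|\le1$. These two facts imply \eqref{eq:par}.
\end{proof}

We define the \emph{bubble} and the \emph{regular part} by
\[
\phi^\bub=Q\Big(\frac\zeta{z-a}\Big),\qquad\phi^\reg=H\cdot0 .
\]
The superscripts $\bub$ and $\reg$ will mark quantities formed from these maps. The $\R^3$-valued function $\Phi(H,y)=H\cdot y^{-1}-H\cdot0$ satisfies $|\partial_H^\alpha\partial_y^\beta\Phi|\lesssim\langle y\rangle^{-1-|\beta|}$ for bounded $H$. Since $\langle y\rangle\sim d/\nu$, \eqref{eq:par} gives
\begin{equation}\label{eq:tail}
u\prec\frac\nu d,\qquad\nabla u\prec\frac\nu{d^2}\qquad\text{for }u=\phi-\phi^\reg\text{ and }u=\phi^\bub-Q(0).
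\end{equation}
If $H-I=\cO_{C^1}(\omega)$, then the difference $\Phi(H,y)-\Phi(I,y)$ of these two functions satisfies
\begin{equation}\label{eq:cross}
\phi-\phi^\reg-\phi^\bub+Q(0)\prec\frac{\omega\nu}d,\qquad\nabla(\phi-\phi^\reg-\phi^\bub)\prec\frac{\omega\nu}{d^2}.
\end{equation}

\subsection{The regular part}

Let $\tau_0=-\log(T-t_0)$, and set
\[
\nu_*(\tau)=\sup_{\tau'\ge\tau_0}e^{-|\tau-\tau'|/4}\nu(\tau'),\qquad\gamma=\liminf_{t\to T}\frac{\log\lambda}{\log s}.
\]
Then $\nu_*\to0$ and $e^{\tau/4}\nu_*$ is nondecreasing. By \eqref{eq:par} and $a\to0$, we have $1\le\gamma<\infty$ and, in the original units,
\begin{equation}\label{eq:a}
\lambda+|a|\lesssim\min(s\nu_*,\ s^{\gamma-\eta}).
\end{equation}
We call the blow-up \emph{fast} if $e^{\tau/4}\nu_*$ is bounded. In this case $\gamma\ge5/4$.

\begin{lem}\label{lem:regular}
The decomposition can be chosen so that
\begin{equation}\label{eq:H}
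H-R=\cO_{C^1}(\nu_*^{2/3}),\qquad\dot R=\cO(\nu_*^{2/3}).
\end{equation}
If the blow-up is fast, then for each $\beta<\gamma-1$ there is a polynomial $P(t,x)$ such that $\phi^\reg=P+\cO_{C^1}(s^\beta)$.
\end{lem}

\begin{proof}
\textbf{Step 1.} The equation for $\phi^\reg$.

Since $\bar\partial H=\xi H$, we have $w^\reg=2\xi\cdot\phi^\reg$. Compare this with \eqref{eq:xi}. Both $w^\reg-w$ and $\phi^\reg\times w^\reg-\phi\times w$ have the form $\mathcal A(\phi,\phi^\reg)w$, where $\mathcal A$ is smooth and vanishes on the diagonal. So $\mathcal A$ obeys the bounds \eqref{eq:tail}. Also $\phi^\reg\times p^\reg-\phi\times p\prec\nu/d$.

Subtract the identities \eqref{eq:cons} for $\phi^\reg$ and $\phi$, and use the bounds on $\nabla w$ and $d^{-1}w$ in Proposition~\ref{prop:reg}. We find that each time derivative of $\phi^\reg\times\Box\phi^\reg$ is at most $\nu^{1-\eta}/d$ times a function bounded in every $L^r$. Hence, for $2<r<\infty$,
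\begin{equation}\label{eq:approx}
\Box\phi^\reg=(|\nabla\phi^\reg|^2-|\partial_t\phi^\reg|^2)\phi^\reg+\cO_{L^r}(\nu^{2/r-\eta}).
\end{equation}

\textbf{Step 2.} Size.

Let $\mathfrak e(\tau)=\|\nabla_{t,x}\phi^\reg\|_{L^\infty}$ in normalized units. Then $\mathfrak e\to0$. By interpolation over earlier times, the nonlinear term in \eqref{eq:approx} is $\cO(\sup_{[\tau-1,\tau]}\mathfrak e^{3/2})$. Cut off near $t_0$, and apply Lemma~\ref{lem:wave}(a) with $r=5/2$:
\[
\mathfrak e(\tau)\lesssim\sup_{\tau'\le\tau}e^{(\tau'-\tau)/2}\big(\mathfrak e^{3/2}+\nu_*^{3/4}\big)(\tau').
\]
Divide by $\nu_*^{3/4}(\tau)$ and take the supremum up to a finite time. Since $\mathfrak e\to0$, the nonlinear term can be absorbed. Thus $\mathfrak e\lesssim\nu_*^{3/4}$.

By \eqref{eq:tail} and $\|w-w^\reg\|_{L^r}\lesssim\nu^{1-\eta}$, the bound \eqref{eq:eps} now holds with $\epsilon=\nu_*^{3/4}$. A second application of Lemma~\ref{lem:dec} gives \eqref{eq:H}. It changes $\nu$ and $\nu_*$ only by bounded factors, and Step 1 remains valid for the new decomposition.

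\textbf{Step 3.} Expansion.

In the fast case, \eqref{eq:H} gives the expansion with $\beta=1/6$ and $P$ constant. Suppose it holds for some $\beta\ge1/6$. Then every expression that is polynomial in $\phi^\reg$ and quadratic in $\nabla_{t,x}\phi^\reg$ equals a polynomial in $(t,x)$ plus $\cO(s^{\beta+1/6})$. By \eqref{eq:approx} with $r$ close to $2$, and Lemma~\ref{lem:wave}(b), the expansion holds for every exponent below $\min(\beta+1/6,\gamma-1)$. Finitely many iterations finish the proof.
\end{proof}

\subsection{Modulation equation}

Let $L=|\log\nu|$ and $c_1=\log2-\frac12$. Extend $\ddot\zeta$ by zero to $t<t_0$. In the original units, define
\[
\mathcal N(t)=(L+c_1)\ddot\zeta(t)+\int_0^\infty\frac{\ddot\zeta(t-\sigma)-\mathbf 1_{\sigma<s}\,\ddot\zeta(t)}\sigma\,d\sigma-\frac{\dot\zeta(t)^2}{2\zeta(t)} .
\]

\begin{prop}[Modulation equation]\label{prop:mod}\
\begin{enumerate}
\item[(i)] We have $\mathcal N=O(\nu_*^{4/3}/s)$.
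\item[(ii)] If the blow-up is fast, then $\mathcal N=P(s)+O(s^{\gamma-2+1/8})$ for a polynomial $P$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), fix the time $t_*$ at which $\mathcal N$ is evaluated. Rotate the target so that $R(t_*)=I$, and put $\omega(\tau)=\min(1,\nu_*(\tau_*)^{2/3}e^{(\tau_*-\tau)/6})$ for $\tau\le\tau_*$. All constants will be independent of $t_*$. For (ii), rotate so that $R(t)\to I$, and put $\omega=s^{1/6}$. The rotation does not change $\zeta$. In both cases, \eqref{eq:H} gives $H-I=\cO_{C^1}(\omega)$, and we have $\nu_*^{2/3}\lesssim\omega$.

Call a function of $t$ \emph{negligible} if it has the form asserted for $\mathcal N$. By \eqref{eq:a}, $u(t,a(t))$ is negligible whenever $u$ is smooth up to the tip of the cone.

\textbf{Step 1.} Reduction to the bubble.

By \eqref{eq:flat}, $\Box\hat w=\partial_t\mathcal G+2\bar\partial\mathcal F$. Let $\chi_0(t)$ vanish near $t_0$ and equal one near $T$. Up to a function that is smooth up to the tip,
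\[
\hat w=\partial_t\Box^{-1}(\chi_0\mathcal G)+2\bar\partial\,\Box^{-1}(\chi_0\mathcal F).
\]
The expression $\mathcal G$ is bilinear in $(\partial_t\phi,\nabla\phi)$. In $\mathcal F$, we use $w=2\xi\cdot\phi$, $w^\reg=2\xi\cdot\phi^\reg$, $w^\bub=0$, and $\xi=\cO(\omega)$. Then \eqref{eq:tail} and \eqref{eq:cross} give
\[
\mathcal G-\mathcal G^\bub-\mathcal G^\reg\prec\frac{\omega\nu}{d^2},\qquad\mathcal F-\mathcal F^\bub-\mathcal F^\reg\prec\frac{\omega\nu}d .
\]
These differences are $\cO_{L^r}(\omega\nu^{1-\eta})$, for some $r>1$ and some $r>2$ respectively. The terms $\mathcal G^\reg$ and $\mathcal F^\reg$ are $\cO(\omega^2)$. In case (ii), by Lemma~\ref{lem:regular}, they are polynomials plus $\cO(s^{\gamma-1+1/6-\eta})$. By Lemma~\ref{lem:wave}, the contributions of all four terms at $x=a(t)$ are negligible.

For $V\in\C^3$, let $\Pi V=\frac14(V_1+iV_2)$. If $v=dQ_W(X)$ is a tangent vector at $Q(W)$, then
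\[
\Pi\hat v=\frac X{(1+|W|^2)^2},\qquad|\Pi\hat v|=\frac{|v|}{2(1+|W|^2)} .
\]
At $x=a(t)$ we have $\phi=H\cdot\infty=Q(\infty)+O(\omega)$. By Proposition~\ref{prop:reg} and Morrey's inequality, $|w|\lesssim\nu^{1-\eta}/s$ at this point. So $\Pi\hat w(t,a(t))$ is negligible.

Since $w^\bub=0$, \eqref{eq:hat} and \eqref{eq:flat} give $\mathcal G^\bub=-2\bar\partial\hat p^\bub$ and $\partial_t\hat p^\bub-\mathcal F^\bub=\widehat{D_tp^\bub}$. We conclude that
\begin{equation}\label{eq:match}
\Box^{-1}(\chi_0\mathcal S)(t,a(t))\ \text{ is negligible},
\end{equation}
where, with $W=\zeta/(z-a)$,
\[
\mathcal S=-2\bar\partial\mathcal J,\qquad\mathcal J=\Pi\widehat{D_tp^\bub}=\frac{\partial_t^2W}{(1+|W|^2)^2}-\frac{2\bar W(\partial_tW)^2}{(1+|W|^2)^3}.
\]
This source is defined on all of $\R^2$. By \eqref{eq:par}, $\mathcal S\prec\nu^3/d^4$.

\textbf{Step 2.} Two moments.

Only the angular mode $e^{-i\theta}$ of $\mathcal J$ about $a$ contributes to radial moments of $\mathcal S$. No term containing $\dot a$ or $\ddot a$ belongs to this mode. With $u=\rho^2/\lambda^2$, Stokes' theorem gives
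\[
-\frac1{2\pi}\int_{B(a,\rho)}\mathcal S=\ddot\zeta\,\frac{u^2}{(1+u)^2}-\frac{2\dot\zeta^2}\zeta\,\frac{u^2}{(1+u)^3}.
\]
Using $\int_0^\infty\frac{u\,du}{(1+u)^3}=\int_0^\infty\frac{u\log u\,du}{(1+u)^3}=\frac12$, we find
\begin{equation}\label{eq:moments}
\frac1{2\pi}\int\mathcal S=-\ddot\zeta,\qquad\frac1{2\pi}\int\mathcal S\log\frac\lambda{|x-a|}=\frac{\ddot\zeta}2+\frac{\dot\zeta^2}{2\zeta}.
\end{equation}

\textbf{Step 3.} Duhamel's formula.

Let $\operatorname{arcosh}_+$ denote $\operatorname{arcosh}$ extended by zero to $(0,1)$. An integration by parts gives
\[
\Box^{-1}(\chi_0\mathcal S)(t,x)=\frac1{2\pi}\int_{\R^2}\int_0^\infty\partial_t(\chi_0\mathcal S)(t-\sigma,x')\operatorname{arcosh}_+\frac\sigma{|x-x'|}\,d\sigma\,dx'.
\]
Write $\operatorname{arcosh}_+u=\log2u+k(u)$. Then $\int_0^\infty(|k|+u|k'|)\,du<\infty$. Split the logarithm as
\[
\log\frac{2\sigma}{|x-x'|}=\log\frac{2s}{\lambda(t)}+\log\frac\sigma s+\log\frac{\lambda(t)}{|x-x'|}.
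\]
We integrate by parts in $\sigma$ in the middle term and use \eqref{eq:moments}. The logarithm then contributes exactly $-\mathcal N(t)$ at $x=a(t)$, up to a smooth function caused by $\chi_0$.

It remains to treat $k$. Decompose $\chi_0\mathcal S$ smoothly into pieces supported where $s\sim s_n=2^{-n}$, and let $r_n(t,x)$ be their contributions. Then $r_n=0$ for $s\ge2s_n$. The $\sigma$-integral of $|k|$ is $O(|x-x'|)$, and that of its $x$-derivative is $O(1)$. Therefore $\mathcal S\prec\nu^3/d^4$ and \eqref{eq:a} give
\[
|\partial_t^jr_n(t,0)|\lesssim_js_n^{-1-j}\nu^{1-\eta}\nu_*,\qquad|\nabla r_n(t,x)|\lesssim s_n^{-2}\nu^{1-\eta},
\]
where $\nu$ and $\nu_*$ are evaluated at $s=s_n$.

In case (i), summation gives $\sum_n|r_n(t,a(t))|\lesssim\nu_*^{2-\eta}/s$. In case (ii), we subtract Taylor polynomials as in the proof of Lemma~\ref{lem:wave}(b). This shows that $\sum_nr_n(t,0)$ is a polynomial plus $O(s^{\gamma-2+1/4-\eta})$. Replacing $0$ by $a(t)$ costs $O(s^{\gamma-\eta}+s^{2\gamma-3-\eta})$, which is negligible since $\gamma\ge5/4$. In view of \eqref{eq:match}, $\mathcal N$ is negligible.
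\end{proof}

\subsection{Integration of the modulation equation}

Fix $0<\kappa\le1/4$. For a function $f$ of subexponential growth on $[\tau_0,\infty)$, put
\[
f_*(\tau)=\sup_{\tau'\ge\tau_0}e^{-\kappa|\tau-\tau'|}|f(\tau')|,\qquad\mathcal Df(\tau)=\int_0^1\frac{f(\tau-\theta)-f(\tau)}\theta\,d\theta .
\]
We have $(f_*)_*=f_*$, and $e^{\kappa\tau}f_*$ is nondecreasing. If $g=o(f_*)$, then $g_*\le\delta f_*+C_\delta e^{-\kappa\tau}$ for each $\delta>0$. If $f\ne0$ for large $\tau$ and $f'=o(f)$, then $f_*\sim|f|$ for large $\tau$.

\begin{lem}\label{lem:env}
Let $f\in C^1$ and $g,h\ge0$ have subexponential growth.
\begin{enumerate}
\item[(a)] If $f'=o(f_*)$ and $e^{\kappa\tau}f_*\to\infty$, then $|f|=f_*$ for large $\tau$.
\item[(b)] If $|Lf+\mathcal Df|\lesssim f_*+g$ and $|f'|\lesssim\nu^{-1/20}h$ for large $\tau$, then
\[
f_*\lesssim\big(g/L+\nu^{1/20}h_*\big)_*+e^{-\kappa\tau}.
\]
\end{enumerate}
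\end{lem}

\begin{proof}
(a) If $|f(\tau)|<f_*(\tau)$, the supremum is attained at some $\tau_1\ne\tau$. There $|f|=f_*$ and, unless $\tau_1=\tau_0$, also $|f'|\ge\kappa|f|$. So $\tau_1$ is bounded and $f_*(\tau)\lesssim e^{-\kappa\tau}$. This is impossible for large $\tau$.

(b) Splitting the integral at $\theta=\nu^{1/10}$ gives $|\mathcal Df|\le\frac14Lf_*+C\nu^{1/20}h_*$. Since $L\to\infty$, we get $|f|\le\frac12f_*+C(g/L+\nu^{1/20}h_*)$ for large $\tau$. Take envelopes and absorb the first term.
\end{proof}

\begin{prop}\label{prop:ode}
The number $\gamma$ is a positive integer, and $s\dot\zeta/\zeta\to-\gamma$. For some real $\vartheta$, we have $\zeta=(e^{i\vartheta}+o(1))\lambda_\gamma$, with $\lambda_\gamma$ as in \eqref{eq:rate1} or \eqref{eq:ratel}.
\end{prop}

\begin{proof}
For $\alpha\ge1$, put $Z=s^{-\alpha}\zeta$ and $v=s^{2-\alpha}\ddot\zeta$. The substitution $\sigma=s(e^\theta-1)$ gives
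\begin{equation}\label{eq:ode}
s^{2-\alpha}\mathcal N=(L+c_1)v+\int_0^\infty\frac{e^{(\alpha-1)\theta}v(\tau-\theta)-v(\tau)}{e^\theta-1}\,d\theta-s^{2-\alpha}\frac{\dot\zeta^2}{2\zeta}.
\end{equation}
By \eqref{eq:par}, the last term is $O(|Z|)$, and $|v|+|v'|\lesssim\nu^{-\eta}|Z|$.

\textbf{Step 1.} Slow variation when the blow-up is not fast.

Take $\alpha=1$ and $\kappa=1/4$. Then $|Z|=\nu$ and $e^{\kappa\tau}\nu_*\to\infty$. Let $b=-\dot\zeta$. We have $b'=-v$ and $Z'=Z-b$. Since $b-Z$ is bounded,
\begin{equation}\label{eq:compat}
b-Z=\int_0^\infty e^{-\theta}v(\tau+\theta)\,d\theta .
\end{equation}
Proposition~\ref{prop:mod}(i) reads
\begin{equation}\label{eq:stable}
(L+c_1)v+\int_0^\infty\frac{v(\tau-\theta)-v(\tau)}{e^\theta-1}\,d\theta=\frac{b^2}{2Z}+O(\nu_*^{4/3}).
\end{equation}
The integral is $\mathcal Dv+O(v_*)$. Lemma~\ref{lem:env}(b), with $g=\nu_*$ and $h=\nu$, gives
\[
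v_*\lesssim(\nu_*/L)_*+e^{-\kappa\tau}=o(\nu_*).
\]
By \eqref{eq:compat}, $Z'=o(Z_*)$. Lemma~\ref{lem:env}(a) now shows that $\nu=\nu_*$ for large $\tau$. Hence $\nu'=o(\nu)$, and the last display improves to $v=O(\nu/L)$. Thus $b'$, $Z'$, and $b-Z$ are all $O(\nu/L)$.

\textbf{Step 2.} The universal constant.

Let $v_0=b^2/(2Z(L+c_1))$. Then $v_0'=O(\nu/L^2)$. The integral in \eqref{eq:stable}, evaluated on $v_0$, is therefore $O(\nu/L^2)$. Lemma~\ref{lem:env}(b), applied to $v-v_0$, gives $v=v_0+O(\nu/L^3)$. By \eqref{eq:compat},
\[
\frac bZ=1+\frac1{2L}+O(L^{-2}).
\]
Consequently,
\begin{equation}\label{eq:b}
-\frac{b'}b=\frac b{2Z(L+c_1)}+O(L^{-3})=\frac1{2(L+c_1-\frac12)}+O(L^{-3}).
\end{equation}

Put $\Lambda=-\log|b|+c_1-\frac12=L+c_1-\frac12+O(1/L)$. The real part of \eqref{eq:b} gives $(\Lambda^2)'=1+O(\Lambda^{-2})$. So $\Lambda^2=\tau+O(\log\tau)$, and
\[
L=\sqrt\tau+\tfrac12-c_1+o(1)=\sqrt\tau+1-\log2+o(1).
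\]
This is \eqref{eq:rate1}, and $\gamma=1$. The imaginary part of \eqref{eq:b} is $O(\tau^{-3/2})$, which is integrable. So the argument of $b$ converges. Finally, $-s\dot\zeta/\zeta=b/Z\to1$.

\textbf{Step 3.} Quantization in the fast case.

Take $\alpha=\gamma$. Choose $\kappa<1/8$ smaller than the distance from $\gamma$ to $\mathbb Z\setminus\{\gamma\}$. We have $L\sim\tau$ and $L'=O(1)$. By the definition of $\gamma$, the functions $Z$, $v$, and $v'$ have subexponential growth, and $Z$ is not $O(e^{-\kappa\tau})$. Since $\zeta$ and $\dot\zeta$ tend to zero,
\begin{equation}\label{eq:Z}
\begin{aligned}
Z&=\int_0^\infty(1-e^{-\theta})e^{-(\gamma-1)\theta}v(\tau+\theta)\,d\theta,\\
s^{1-\gamma}\dot\zeta&=-\int_0^\infty e^{-(\gamma-1)\theta}v(\tau+\theta)\,d\theta .
\end{aligned}
\end{equation}
In particular $|Z|\lesssim v_*$, so $e^{\kappa\tau}v_*\to\infty$.

In \eqref{eq:ode}, expand $e^{(\gamma-1)\theta}/(e^\theta-1)=\sum_{n\ge0}e^{(\gamma-2-n)\theta}$. For $n<\gamma-2$,
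\[
\int_0^\infty e^{(\gamma-2-n)\theta}v(\tau-\theta)\,d\theta=C_ns^{n+2-\gamma}-\int_0^\infty e^{-(\gamma-2-n)\theta}v(\tau+\theta)\,d\theta ,
\]
and the last integral is $O(v_*)$. The term $n=\gamma-2$, if present, contributes $\int_{\tau_0}^\tau v$. The rest of the integral in \eqref{eq:ode} is $\mathcal Dv+O(v_*)$. Proposition~\ref{prop:mod}(ii) therefore gives
\begin{equation}\label{eq:fast}
Lv+\mathcal Dv+V=\sum_{n<\gamma-2}C_n's^{n+2-\gamma}+O(v_*+e^{-\kappa\tau}).
\end{equation}
Here $V=0$ if $\gamma\notin\mathbb Z$, and $V$ is a primitive of $v$ if $\gamma\in\mathbb Z$. All terms outside the sum have subexponential growth, so every $C_n'$ vanishes.

Apply Lemma~\ref{lem:env}(b) with $h=|Z|\lesssim v_*$, and absorb the term containing $h$. We obtain
\[
v_*\lesssim(V/L)_*+e^{-\kappa\tau}.
\]
Hence $e^{\kappa\tau}V_*\to\infty$. In particular $V\not\equiv0$, so $\gamma$ is an integer, and $\gamma\ge2$.

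\textbf{Step 4.} The logarithmic correction.

We now have $V'=v=o(V_*)$. By Lemma~\ref{lem:env}(a), $|V|=V_*$ for large $\tau$. It follows that $v_*\lesssim|V|/\tau$, that $\log|V|=O(\log\tau)$, and that $(V/L)'=O(|V|/\tau^2)$.

By \eqref{eq:fast}, the function $f=v+V/L$ satisfies $|Lf+\mathcal Df|\lesssim|V|/\tau$. Lemma~\ref{lem:env}(b) gives
\[
v=-V/L+O(|V|/\tau^2).
\]
Inserting this in \eqref{eq:Z}, we get $s\dot\zeta/\zeta\to-\gamma$ and
\[
Z=-\frac{V}{\gamma(\gamma-1)L}\big(1+O(1/\tau)\big).
\]
Thus $L=(\gamma-1)\tau-\log|Z|=(\gamma-1)\tau+O(\log\tau)$, and
\[
\frac{V'}V=-\frac1{(\gamma-1)\tau}+O\Big(\frac{\log\tau}{\tau^2}\Big).
\]
So $\tau^{1/(\gamma-1)}V$ has a nonzero complex limit. The same then holds for $\tau^{\gamma/(\gamma-1)}Z$, which gives \eqref{eq:ratel} and the convergence of the phase.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to show that the center moves by less than the scale.

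\textbf{Step 1.} We claim that $\dot a=o(\nu)$.

By Proposition~\ref{prop:ode}, $\int_\tau^\infty\nu^\alpha\,d\tau'\lesssim\nu^{\alpha-\eta}$ for every $\alpha>0$. By \eqref{eq:H}, $R(t)$ converges. After a rotation of the target, $H-I=\cO_{C^1}(\nu^c)$ for some $0<c<1/2$.

Work in normalized units and put $\mu=\nu^{1-c}$. For a radial cutoff $\chi$ equal to one near the origin, consider the local momentum
\[
\mathcal P=\int\chi\Big(\frac{x-a}\mu\Big)\,\partial_t\phi\cdot\nabla\phi\,dx .
\]
On the support of the cutoff we have $1\lesssim\nu/d^2$. By \eqref{eq:tail} and \eqref{eq:cross}, replacing $\phi$ by $\phi^\bub$ changes the integrand by $O(\nu^{1+c-\eta}/d^2)$. For $\phi^\bub$, the part containing $\dot\zeta$ is odd in $x-a$. Hence
\begin{equation}\label{eq:mom}
\mathcal P=-(4\pi+o(1))\dot a+O(\nu^{1+c-\eta}).
\end{equation}

The flux of the momentum density is the spatial stress tensor. Its trace is $|p|^2$ and its traceless part is the Hopf differential $q\bar w$. Therefore
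\[
|\mathcal P'|\lesssim\int_{d\sim\mu}\big(\mu^{-1}(|q||w|+|p|^2)+|p||\nabla\phi|\big).
\]
On this annulus, $|p|\lesssim\nu^{c-\eta}$ and $|\nabla\phi|\lesssim\nu^{1-\eta}/\mu^2$. To estimate $w$, note that $\|w\|_{L^\infty}\lesssim\nu^c$ and $|D_-w|=|D_tp|\lesssim\nu^{-\eta}(\nu/d+\nu^c)$. Lemma~\ref{lem:flat} with $r=2/c$, Morrey's inequality, and \eqref{eq:mean} give
\[
|w|\lesssim\nu^{c-\eta}\mu^{1-c}=\nu^{c^2-\eta}\mu\qquad\text{for }d\sim\mu .
\]
Thus $|\mathcal P'|\lesssim\nu^{1+c^2-\eta}$. The quantity $\mathcal P$ is scale invariant and tends to zero. Integrating from $\tau=\infty$ and using \eqref{eq:mom} proves the claim.

\textbf{Step 2.} Conclusion.

By Step 1 and Proposition~\ref{prop:ode}, $a=o(\lambda)$. By \eqref{eq:cross} with $\omega=\nu^c$, the difference $\phi-\phi^\bub$ tends to zero in the first three norms of \eqref{eq:conv}. The same is true of $\phi^\bub-Q(e^{i\vartheta}\lambda_\gamma/z)$. The map $W\mapsto e^{i\vartheta}/W$ is a rotation of $\Sp$. Together with \eqref{eq:bubble}, this proves \eqref{eq:conv} with $\gamma$ in place of $\ell$.

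Finally, with $W=\zeta/(z-a)$, we have uniformly on $B_{Ks}$
\[
s|\partial_t\phi|=\frac{2|W|}{1+|W|^2}\,\Big|\frac{s\dot\zeta}\zeta\Big|+o(1).
\]
The supremum of the right side tends to $\gamma$. Hence $\ell=\gamma$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
If $E<8\pi$, then $E_*<8\pi$. Otherwise we may assume that the degree is one, $E<12\pi$, and $\ell<\infty$. Then
\[
\int|q|^2\le2E+8\pi<32\pi,\qquad\int|w|^2\le2E-8\pi<16\pi .
\]
A harmonic map of degree $k>0$ has $\int|q|^2=16\pi k$, and one of degree $-k$ has $\int|w|^2=16\pi k$. So in Step 4 of the proof of Proposition~\ref{prop:bubble} there is at most one nonconstant limit, and it has degree one. That was the only use of $E_*<8\pi$ in that proof. Hence $E_*=4\pi$, and Theorem~\ref{thm:main} applies.
\end{proof}

\appendix

\section{Elliptic estimates}

In this appendix, $\phi$ is any smooth map from a planar domain to $\Sp$.

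\begin{lem}\label{lem:flat}
For $1<r<\infty$ and every compactly supported tangent field $v$,
\[
\|\nabla v\|_{L^r}+\||\nabla\phi|v\|_{L^r}\lesssim_r\|D_-v\|_{L^r}+\||w|v\|_{L^r},
\]
with a constant independent of $\phi$.
\end{lem}

\begin{proof}
By \eqref{eq:hat}, $|\nabla\hat v|^2=2\sum_j|D_jv|^2+|\nabla\phi|^2|v|^2$ and $|\partial\hat v|\lesssim|D_-v|+|w||v|$. Apply the Calder\'on--Zygmund inequality $\|\nabla\hat v\|_{L^r}\lesssim\|\partial\hat v\|_{L^r}$.
\end{proof}

\begin{lem}\label{lem:trace}
Let $\psi\ge0$ be Lipschitz, with compact support in an open set on which $\|\nabla\phi\|_{L^2}\le\eta\le1$. Then
\[
\int|\nabla\phi|^2\psi^2\lesssim\int|w|^2\psi^2+\eta^2\int|\nabla\psi|^2 .
\]
\end{lem}

\begin{proof}
We may assume that $\psi$ is smooth. We have $|\nabla\phi|^2=|w|^2+2J$, where $J=\phi\cdot(\partial_1\phi\times\partial_2\phi)$. For a regular value $\sigma>0$, put $l(\sigma)=\int_{\psi=\sigma}|\nabla\phi|$.

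A closed curve of length $l$ on $\Sp$ bounds a disc of area $O(l^2)$. Hence $\int_{\psi>\sigma}J$ is within $O(l(\sigma)^2)$ of $4\pi\mathbb Z$. Its modulus is at most $1/2$, so it is $O(l(\sigma)^2)$.

Let $A_k=\{2^{k-1}<\psi<2^k\}$. By the coarea formula, there is a regular value $\sigma\in(2^{k-1},2^k)$ with $l(\sigma)\lesssim2^{-k}\eta\|\nabla\psi\|_{L^2(A_k)}$. Therefore
\[
\int_{\psi>2^k}|\nabla\phi|^2\le\int_{\psi>2^{k-1}}|w|^2+C4^{-k}\eta^2\int_{A_k}|\nabla\psi|^2 .
\]
Multiply by $4^k$ and sum over $k\in\mathbb Z$.
\end{proof}

The next lemma is a form of the Carleman similarity principle; compare \cite{FHS}.

\begin{lem}\label{lem:sim}
Let $\xi:\C\to\mathfrak{sl}_2(\C)$ be smooth, supported in a fixed disc, and small in $L^4$. Then the equation $G=I+\frac1{\pi z}*(\xi G)$ has a unique bounded solution. It satisfies $\bar\partial G=\xi G$, $\det G=1$, and
\[
\|G-I\|_{L^\infty}\lesssim\|\xi\|_{L^4},\qquad\|\nabla G\|_{L^r}\lesssim_r\|\xi\|_{L^r}\quad(1<r<\infty).
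\]
The map $G^{-1}\cdot\phi$ is holomorphic on any open set where $2\xi\cdot\phi=w$.

In particular, suppose that $\|\nabla\phi\|_{L^2(B_2)}+\|w\|_{L^4(B_2)}\le\eta\ll1$. Then on $B_1$ the oscillation of $\phi$ is $O(\eta)$, and $|\nabla\phi|\lesssim\eta+u$, where $\|u\|_{L^r}\lesssim_r\|w\|_{L^r(B_2)}$ for $1<r<\infty$.
\end{lem}

\begin{proof}
The integral operator is a contraction on $L^\infty$. The gradient bound is the Calder\'on--Zygmund inequality. Since $\xi$ is traceless, $\det G$ is entire, and it tends to $1$ at infinity. The action of $SL_2(\C)$ is holomorphic in both variables. So for $\phi=G\cdot F$ we have $\frac12w=\xi\cdot\phi+G_*\bar\partial F$, which proves holomorphy.

For the last assertion, let $\xi$ be a cutoff of the matrix in \eqref{eq:xi}. The holomorphic map $F$ has energy $O(\eta^2)$. By the small energy gradient estimate, $|\nabla F|\lesssim\eta$ on $B_1$. Take $u=|\nabla G|$.
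\end{proof}

\section{Linear waves near the tip of the cone}

Let $F$ be smooth on $\cC_K$ and vanish near $t=t_0$. Let $u=\Box^{-1}F$ be the solution with zero data at $t_0$. In normalized units, $u$ scales like $\phi$ and $F$ scales like $\Box\phi$.

\begin{lem}\label{lem:wave}
Assume $F=\cO_{L^r}(\mathfrak m)$ with $r>1$.
\begin{enumerate}
\item[(a)] In normalized units, $|\partial_tu|\lesssim\sup_{\tau'\le\tau}e^{(\tau'-\tau)/2}\mathfrak m(\tau')$. If $r>2$, the same bound holds for $\nabla u$.
\item[(b)] If $\mathfrak m=s^\beta$ with $\beta>0$ and $\beta\notin\mathbb Z$, then $u=P+\cO(s^\beta)$ for a polynomial $P(t,x)$. If $r>2$, the remainder is $\cO_{C^1}(s^\beta)$.
\end{enumerate}
If $F$ vanishes near $T$, or equals a polynomial there, then $u$ is smooth up to the tip.
\end{lem}

\begin{proof}
Write $F=\sum F_n$ by a smooth partition in time, with $F_n$ supported in $s_n/2\le s\le2s_n$ and $s_n=2^{-n}$. Let $u_n=\Box^{-1}F_n$. Then $u_n=0$ for $s\ge2s_n$, and
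\[
u_n(t,x)=\frac1{2\pi}\int_{\R^2}\int_0^\infty F_n(t-|x-x'|\cosh\theta,\,x')\,d\theta\,dx' .
\]
This uses only values of $F$ in $\cC_K$ before the time $t$.

Rescale so that $s_n=1$. Let $\mathfrak m_n$ be the supremum of $\mathfrak m$ over the times before $t$ in the support of $F_n$. Put $M_j(x')=\sup_{t'\le t}|\partial_t^jF_n(t',x')|$. Integrating the next derivative in time gives $\|M_j\|_{L^r}\lesssim_j\mathfrak m_n$.

Only $|x-x'|\cosh\theta\le2$ contributes. The inner integral is therefore $O(\langle\log|x-x'|\rangle M_0)$, and its $x$-derivatives of order $k\ge1$ are $O(|x-x'|^{-k}\sum_{j\le k}M_j)$. Time derivatives fall on $F_n$. Hence $|\partial_t^ju_n|\lesssim_j\mathfrak m_n$. If $r>2$, then also $|\nabla\partial_t^ju_n|\lesssim_j\mathfrak m_n$. Undoing the scaling and summing over $n$ proves (a).

Now let $s\le cs_n$ with $c$ small. For $|x'|\ge1/8$ we have $|x-x'|\gtrsim1$, so the preceding bounds control derivatives of all orders. For $|x'|\le1/8$, the kernel $((t-t')^2-|x-x'|^2)^{-1/2}$ is smooth on the support of $F_n$. In the original units,
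\[
|\nabla_{t,x}^ku_n|\lesssim_k\mathfrak m_ns_n^{-k}\qquad(s\le cs_n,\ k\ge0).
\]
This proves the last assertion, since a source that is smooth on $\R^{1+2}$ gives a smooth solution.

For (b), let $P_n$ be the Taylor polynomial of $u_n$ at $(T,0)$ of degree $k=\lfloor\beta\rfloor$. The series $P=\sum P_n$ converges. If $s\le cs_n$, then $u_n-P_n=\cO_{C^1}(s_n^\beta(s/s_n)^{k+1})$. If $s>cs_n$, then $P_n=\cO_{C^1}(s_n^\beta(s/s_n)^k)$, and only boundedly many of these $u_n$ are nonzero. Since $k<\beta<k+1$, summation proves (b).
\end{proof}

\end{document}
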